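\documentclass[final]{siamltex}
\usepackage{amsmath, amsfonts, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\bT}{{\bf T}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\bR}{{\bf R}}
\newcommand{\bE}{{\bf E}\,}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\si}{\sigma}
\newcommand{\ze}{\zeta}
\newcommand{\vt}{\vartheta}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\db}{\,\bar{d}}
\newcommand{\jz}{\langle\zeta\rangle}
\newcommand{\Ret}{{\rm Re}\,}
\newcommand{\Imt}{{\rm Im}\,}
\newcommand{\tr}{{\rm tr}\,}

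\title{Determinants of Multilevel Toeplitz Matrices with Fisher-Hartwig Symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Fisher-Hartwig formula in every dimension for sectorial symbols whose zeros, poles, and discontinuities lie on arbitrary real-analytic sets, the poles being subject to a Muckenhoupt condition. On the $n$th dilate of a lattice polytope, the logarithm of the determinant is a polynomial in $n$ plus $n^\mu Q(\log n)+O(n^{\mu-\de})$, where $Q$ is a polynomial and $\mu$ is a rational number, which need not be an integer. The result covers all nonnegative trigonometric polynomials as well as the covariance matrices of fractional random fields with long memory.
\end{abstract}

\section{Introduction}\label{S1}

Let $P\subset\bR^d$ be a convex polytope with nonempty interior and with vertices in $\bZ^d$, and put $\La_n=nP\cap\bZ^d$. An integrable function $a$ on $\bT^d=\bR^d/2\pi\bZ^d$ generates the $d$-level Toeplitz matrices
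\[T_n(a)=(a_{x-y})_{x,y\in\La_n},\quad a_x=\int_{\bT^d}a(\xi)e^{-ix\cdot\xi}\db\xi,\quad \db\xi:=(2\pi)^{-d}d\xi.\]
This paper is about the growth of $\det T_n(a)$ as $n\to\infty$. The values of $a$ may be square matrices. Their Hermitian parts $\Ret a$ will be positive definite almost everywhere, and $\log\det$ stands for the trace of the principal logarithm.

If $a$ is smooth and positive, then $\log\det T_n(a)$ is a polynomial in $n$ up to a rapidly decreasing error. For $d=1$, the Fisher-Hartwig formula tells us that zeros, poles, and jumps of $a$ add a multiple of $\log n$. For $d\ge2$, singularities may fill curves and surfaces, and these may cross or degenerate. We consider the symbols
\begin{equation}\label{sym}
a(\xi)=w(\xi)\,b\left(\xi,\frac{f_1(\xi)}{|f_1(\xi)|},\ldots,\frac{f_R(\xi)}{|f_R(\xi)|}\right),\qquad w=\prod_{j=1}^R|f_j|^{-2\al_j}.
\end{equation}
Here the $f_j:\bT^d\to\bR^{k_j}$ are real-analytic maps, none of which vanishes identically and at least one of which has a zero. The $\al_j$ are real, and $b$ is a $C^\infty$ matrix function on $\bT^d\times\prod S^{k_j-1}$ with $\Ret b>0$. We require that $w$ satisfy Muckenhoupt's condition $A_\infty$, in the form
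\begin{equation}\label{Ainf}
\Big(\frac1{|B|}\int_Bw^p\Big)^{1/p}\le C\exp\Big(\frac1{|B|}\int_B\log w\Big)
\end{equation}
for some $p>1$ and all cubes $B$ of side at most $1$. This is automatic if all $\al_j\le0$. Thus every real-analytic $a\ge0$, $a\not\equiv0$, that has a zero is admitted: take $f_1=a$ and $\al_1=-1/2$. A scalar $f_j$ allows a jump across the set $f_j=0$. For $d=1$, the maps $f_j(\xi)=e^{i\xi}-t_j$ produce the usual Fisher-Hartwig singularities.

Fix $M\ge1$ such that no $f_j$ has a zero of order greater than $M$. For $0<\eps\le1$, let
\begin{equation}\label{Z}
F_j(\xi,\eps)^2=\sum_{|\ga|\le M}\eps^{2|\ga|}|\partial^\ga f_j(\xi)|^2,\qquad
Z_\eps=\bigcup_j\{\xi:F_j(\xi,\eps)\ge2|f_j(\xi)|\}.
\end{equation}
One may think of $Z_\eps$ as the set on which $a$ looks singular at resolution $\eps$. Its measure is asymptotic to a positive multiple of $\eps^{d-\mu}|\log\eps|^s$, with a rational number $\mu\in[0,d)$ and an integer $s\ge0$. We prove (Theorem \ref{main}) that
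\begin{equation}\label{res}
\log\det T_n(a)=\sum_{\mu<j\le d}c_jn^j+n^\mu Q(\log n)+O(n^{\mu-\de})
\end{equation}
for some $\de>0$. The polynomial $Q$ has degree at most $s$ if $\mu\notin\bZ$ and at most $s+1$ if $\mu\in\bZ$.

If the singularities are nondegenerate and fill a manifold $\Sigma$ of dimension $m$, then $\mu=m$ and $s=0$, and the coefficient of $n^m\log n$ is the integral over $\Sigma$ of a local exponent (Theorem \ref{man}). For isolated singularities this gives
\[\det T_n(a)\sim E\,n^{\Omega}\exp(c_dn^d+\ldots+c_1n),\quad E\ne0.\]
For scalar symbols we compute the local exponent in codimension one and for quadratic zeros in codimension two. We also show that fractional powers do occur: for $P=[0,1]^2$ and $a=(2-2\cos\xi_1)+(2-2\cos\xi_2)^2$, the third term in (\ref{res}) is $-\zeta(3/2)\sqrt{n/8\pi}$. In general $Q$ may vanish, and we have no closed formulas for all the coefficients. Symbols that are not sectorial are not treated.

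The case $d=1$ and its history are presented in \cite{BS}, \cite{DIK}. For smooth symbols in several variables, the first two terms go back to \cite{Wi60}, \cite{Lin}, and full expansions on domains with corners are in \cite{Tho}, \cite{Die}, \cite{Pf}. Singular symbols have mostly been studied for Wiener-Hopf operators. For a jump across a hypersurface, Sobolev \cite{Sob} proved Widom's conjecture on the term of order $n^{d-1}\log n$. For the point discontinuity of the Dirac symbol and for cubes, Bollmann \cite{Bol} obtained a trace expansion with remainder $O(\log n)$, and he found the logarithmic term for test polynomials of degree at most three. The one well understood case of a zero is the planar discrete Laplacian \cite{DD}, \cite{Ken}, \cite{IK}, \cite{Gre}, where the logarithmic term is the corner term of Cardy and Peschel \cite{CP}. These works rely on explicit diagonalization, dimers, or random walks, which are not available for the symbols (\ref{sym}).

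Our starting point is the paper \cite{BV}, in which B\"ottcher and Virtanen find the norms of Toeplitz matrices with Fisher-Hartwig symbols by Widom's device \cite{Wi63} of rescaling the matrix to an operator on a fixed continuous domain. We rescale at every frequency $\xi$ and every resolution $\eps$ and then integrate over $\xi$ and $\eps$. The integration over $\eps$ plays the part of the integration of the heat trace over time in \cite{IK}. The integration over $\xi$ is governed by the theorems of \cite{CLR}, \cite{CM} on subanalytic integrals. The $F_j$ are modeled on H\"ormander's weight functions \cite[\S 10.1]{Ho}, and symbols with a local scale and amplitude were used for trace formulas in \cite{LSS}.

For $a\ge0$, the matrix $T_n(a)$ is the covariance matrix of a stationary random field observed on $\La_n$, and $\log\det T_n(a)$ enters the Gaussian likelihood and the entropy. Formula (\ref{res}) applies to every finite moving average, invertible or not. It also applies to the long-memory densities $(\sum_i|e^{i\xi_i}-1|^2)^{-\al}b(\xi)$ in the whole stationary range $\al<d/2$.

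\section{Slowly Varying Symbols}\label{S2}

Functions on $\bT^d$ are regarded as periodic functions on $\bR^d$. We write $\jz=(1+|\ze|^2)^{1/2}$ and $B_r=\{|x|\le r\}$. We fix a $C^\infty$ function $\ph\ge0$ supported in $B_1$ with $\ph(0)>0$ and $\int\ph=1$, and we put $\ph_\si=\si^{-d}\ph(\cdot/\si)$.

Let $0<\eps\le1$. A {\em weight of scale} $\eps$ is a smooth function $w>0$ on $\bR^d$ such that
\[w(\xi+\eps\ze)\le C\jz^Aw(\xi),\qquad|\partial^\ga w|\le C_\ga\eps^{-|\ga|}w.\]
A matrix function $g$ is {\em dominated} by $w$ if $|\partial^\ga g|\le C_\ga\eps^{-|\ga|}w$ for all $\ga$, and it is {\em regular} if in addition $\Ret g\ge wI/C$. We call $w$ and $g$ {\em normalized} if $1/C\le w(0)\le C$. In this section and the next, $w$ is such a weight. The positive constants $C,c,\de$ may change from line to line. They depend only on $P$, on the order of the matrices, and on the constants in the hypotheses, among which is the exponent $A\ge1$. The letter $L$ denotes an arbitrarily large integer, on which $C$ may depend.

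For a finite set $\La\subset\bZ^d$ and periodic $g$, put $T_\La(g)=(g_{x-y})_{x,y\in\La}$. With $\hat u(\xi)=\sum u(x)e^{ix\cdot\xi}$ we have $(T_\La(g)u,u)=\int(g\hat u,\hat u)\db\xi$. Let
\[K_n(g)=\sum_{x,y\in\La_n}[T_n^{-1}(g)]_{x,y}\]
be the reciprocal Christoffel function at the origin. If $g$ is Hermitian and positive, then for every vector $v$
\begin{equation}\label{var}
(K_n(g)v,v)=\max_{u\ne0}\frac{|(\hat u(0),v)|^2}{(T_n(g)u,u)}.
\end{equation}
By the Cauchy-Schwarz inequality,
\begin{equation}\label{sec}
\Ret T_n(g)\ge c\,T_n(wI)\quad\mbox{implies}\quad|K_n(g)|\le K_n(w)/c.
\end{equation}
For a differentiable family $g_\tau$, the identity $(\log\det T)'=\tr(T^{-1}T')$ reads
\begin{equation}\label{der}
\frac{d}{d\tau}\log\det T_n(g_\tau)=\int_{\bT^d}\tr\big[\partial_\tau g_\tau(\xi)\,K_n(g_\tau(\xi+\cdot))\big]\db\xi.
\end{equation}
By {\em interpolation} we mean the following fact: if a polynomial of degree at most $k$ is bounded by $X$ at the points $t_0,2t_0,\ldots,(k+1)t_0$, then its $j$th coefficient is at most $C_kXt_0^{-j}$.

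Write $P=\{x:\nu_i\cdot x\le p_i\}$ with the outer unit normals $\nu_i$ of the facets, and put $P(t,y)=\{x:\nu_i\cdot x\le tp_i-y_i\}$. For a nonempty compact set $S$, let $y_i(S)=\max_{x\in S}\nu_i\cdot x$ and
\[\cL_n(S)=\#\{z\in\bZ^d:z+S\subset nP\}=\#\big(P(n,y(S))\cap\bZ^d\big).\]

\begin{lem}\label{count}
There is a $C_0$ such that, for $t\ge t_0>C_0|y|$,
\[P(t,y)=(t-t_0)P+P(t_0,y)\ne\emptyset.\]
If $S\subset B_r$ and $r\ge1$, then $\cL_n(S)$ is a polynomial in $n$ of degree at most $d$ for $n\ge Cr$.
\end{lem}

{\em Proof.} The set $P(t_0,y)$ is nonempty because $P$ has interior points, and the inclusion $\supset$ is obvious. A vertex of $P(t,y)$ solves $d$ independent equations $\nu_i\cdot x=tp_i-y_i$. It therefore equals $tv+u$, where $v$ belongs to a finite set depending only on $P$ and $|u|\le C|y|$. For every $i$ we have $t(p_i-\nu_i\cdot v)\ge y_i+\nu_i\cdot u$. The numbers $p_i-\nu_i\cdot v$ range over a finite set. Hence, for large $C_0$, none of them is negative, and the inequalities remain true with $t_0$ in place of $t$. Thus $v\in P$ and $t_0v+u\in P(t_0,y)$, which proves $\subset$.

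For a fixed polytope $P'$, the map $P\mapsto\#((P+P')\cap\bZ^d)$ is a valuation on lattice polytopes which is invariant under lattice translations. By McMullen's theorem \cite{McM}, the value of such a valuation at $kP$ is a polynomial in $k\in{\bf N}$ of degree at most $d$. This gives the second assertion. $\quad\square$

Now let $g$ be periodic, normalized, and regular with a periodic weight $w$ of scale $\eps$. Put $e(x)=\ph(\eps x)/\sum_{z\in\bZ^d}\ph(\eps z)$ and
\[k(\La)=\sum_{x,y\in\La}[T_\La^{-1}(g)]_{x,y}\,e(y).\]
The translates of $e$ sum to $1$, and so
\begin{equation}\label{sum}
K_n(g)=\sum_{z\in\bZ^d}k(\La_n-z).
\end{equation}
Only the points $z$ within distance $1/\eps$ of $\La_n$ contribute.

\begin{lem}\label{loc}
For all finite $\La$ and all $r\ge1/\eps$,
\[|k(\La)|\le C,\qquad|k(\La)-k(\La\cap B_r)|\le C(\eps r)^{-L}.\]
\end{lem}

{\em Proof.} Let $X^\ga$ be multiplication by $(\eps x)^\ga$, and put
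\[\|u\|_\pm^2=\int_{\bT^d}w^{\pm1}|\hat u|^2\db\xi,\qquad\|u\|_{(L)}=\sum_{|\ga|\le L}\|X^\ga u\|_+.\]
The Gagliardo-Nirenberg inequality for $\hat u(\eps\,\cdot)$ on $B_1$ gives
\begin{equation}\label{GN}
|\hat u(0)|\le C\eps^{-d/2}\|u\|_+^{1/2}\|u\|_{(d)}^{1/2}.
\end{equation}
Let $G_\La$ be $T_\La^{-1}(g)$, extended by zero, and let $T_\infty(g)=(g_{x-y})_{x,y\in\bZ^d}$. Since $\Ret g\ge cwI$, we have $\|G_\La u\|_+\le C\|u\|_-$. Moreover,
\[[X_j,G_\La]=-G_\La[X_j,T_\infty(g)]G_\La,\qquad[X_j,T_\infty(g)]=T_\infty(-i\eps\partial_jg).\]
Consequently, all iterated commutators of $G_\La$ with the $X_j$ are bounded from $\|\cdot\|_-$ to $\|\cdot\|_+$, uniformly in $\La$. By Poisson summation, $|\widehat{X^\ga e}(\xi)|\le C\langle\xi/\eps\rangle^{-L}$ on $[-\pi,\pi]^d$, whence $\|X^\ga e\|_-\le C\eps^{d/2}$. For a unit vector $v$, the sequences $u=G_\La(ev)$ and $u'=G_{\La\cap B_r}(ev)$ therefore satisfy
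\[\|u\|_{(L)}+\|u'\|_{(L)}\le C\eps^{d/2}.\]
As $k(\La)v=\hat u(0)$, the first estimate follows from (\ref{GN}).

Let $\chi$ be smooth, supported in $B_1$, and equal to $1$ on $B_{1/2}$. The sequence $T_\infty(g)(u-u')$ vanishes on $\La\cap B_r$. Pairing it with $\chi(x/r)u-u'$ we obtain
\[\|u-u'\|_+\le C\|(1-\chi(x/r))u\|_+.\]
For $2L>d$, the function $(1-\chi(x))|x|^{-2L}$ has a rapidly decreasing Fourier transform, and multiplication by $e^{ix\cdot\ze/r}$ has norm at most $C\jz^{A/2}$ with respect to $\|\cdot\|_+$. Hence
\[\|u-u'\|_+\le C\big\||x/r|^{2L}u\big\|_+\le C(\eps r)^{-2L}\eps^{d/2}.\]
It remains to apply (\ref{GN}) to $u-u'$. $\quad\square$

\begin{prop}\label{poly}
There are matrices $\ka_j(g)$ with $|\ka_j(g)|\le C$ such that
\[\Big|\eps^dK_n(g)-\sum_{j=0}^d\ka_j(g)\,t^j\Big|\le Ct^{-L}\quad\mbox{for}\quad t=\eps n\ge1.\]
Furthermore, $\ka_d(g)=|P|\,g(0)^{-1}$.
\end{prop}

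{\em Proof.} By (\ref{sum}) and Lemma \ref{loc}, $|\eps^dK_n(g)|\le Ct^d$. For $r=2^i/\eps$, $i\ge0$, put $K_{n,i}=\sum_zk((\La_n-z)\cap B_r)$. Then
\[\eps^d|K_n(g)-K_{n,i}|\le Ct^d2^{-iL}.\]
By M\"obius inversion, $k(\La)=\sum_{\emptyset\ne S\subset\La}k^*(S)$ with certain matrices $k^*(S)$. Thus $K_{n,i}=\sum_Sk^*(S)\cL_n(S)$, the sum over the nonempty subsets of $B_r\cap\bZ^d$. Lemma \ref{count} yields a polynomial $\pi_i$ of degree at most $d$ with $\eps^dK_{n,i}=\pi_i(t)$ for $t\ge C_12^i$.

By interpolation, $\pi_0$ has bounded coefficients, and the $j$th coefficient of $\pi_{i+1}-\pi_i$ is $O(2^{i(d-L-j)})$. So the $\pi_i$ converge to a polynomial $\sum\ka_jt^j$ with bounded coefficients. The choice $C_12^i\le t<C_12^{i+1}$ gives the estimate with $L-d$ in place of $L$, and for $t<C_1$ the estimate is trivial.

The leading coefficient of $\pi_i$ is $|P|\,k(B_r\cap\bZ^d)$. As $r\to\infty$, the Galerkin solutions $G_{B_r\cap\bZ^d}(ev)$ converge to $T_\infty(g^{-1})ev$ in $\|\cdot\|_+$. Since $\hat e(0)=1$, we infer from (\ref{GN}) that $k(B_r\cap\bZ^d)\to g(0)^{-1}$. $\quad\square$

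\begin{cor}\label{smooth}
If $g$ is periodic and regular of scale $\eps$, but not necessarily normalized, then for $n\ge1/\eps$
\[\log\det T_n(g)=\sum_{j=0}^dc_jn^j+O\big(\eps^{-d}(\eps n)^{-L}\max(w+w^{-1})\big),\]
where $c_d=|P|\int\tr\log g\db\xi$.
\end{cor}

{\em Proof.} The symbols $g_\tau=(1-\tau)I+\tau g$, $0\le\tau\le1$, are regular with the weights $w_\tau=1-\tau+\tau w$. Apply Proposition \ref{poly} to $g_\tau(\xi+\cdot)/w_\tau(\xi)$ and integrate (\ref{der}). $\quad\square$

\section{Comparison of Two Lattices}\label{S3}

We now show that $\eps^dK_n(g)$ depends essentially only on $\eps n$ and on $g(\eps\,\cdot)$. We pass from one lattice to another through functions on $\bR^d$. This enlarges supports slightly, and the following lemma repairs the damage. Let $P_0$ be a translate of $P$ with the origin in its interior. Let $h$ be Hermitian and regular of scale $1$, and for vector functions $U\in C_0^\infty(\bR^d)$ put
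\[\hat U(\ze)=\int U(x)e^{ix\cdot\ze}dx,\qquad\cE(U)=\int_{\bR^d}(h\hat U,\hat U)\db\ze.\]

\begin{lem}\label{shrink}
Let $t\ge1$ and $0<\varrho\le c$. If $U$ is supported in $(t+\varrho)P_0$, then there is a smooth $U'$ supported in $(t-\varrho)P_0$ with $\hat U'(0)=\hat U(0)$ and $\cE(U')\le(1+C\varrho^\de)\,\cE(U)$.
\end{lem}

{\em Proof.} For $\varrho\le\si\le\si_0$, put $\la=1+\si/\si_0$ and $U_\si(x)=\la^d(U*\ph_\si)(\la x)$. If the constant $\si_0$ is small enough, then $U_\si$ is supported in $(t-\varrho)P_0$. We have $\hat U_\si(0)=\hat U(0)$ and
\[\cE(U_\si)=\la^d\int|\hat\ph(\si\ze)|^2\big(h(\la\ze)\hat U(\ze),\hat U(\ze)\big)\db\ze.\]
With $y=\si\jz$, regularity gives $h(\la\ze)\le(1+Cy\langle y\rangle^A)h(\ze)$. Also $\la^d\le1+Cy$ and $|\hat\ph(\si\ze)|\le\min(1,Cy^{-L})$. Hence, with some $C_1\ge1$,
\[\cE(U_\si)\le\int q(\si\jz)(h\hat U,\hat U)\db\ze,\qquad q(y)=\left\{\begin{array}{ll}1+C_1y&\mbox{for }y\le1,\\C_1/y&\mbox{for }y>1.\end{array}\right.\]
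We average over $\si$. For $\de=1/(3C_1)$ and every $y_0>0$,
\[\int_{y_0}^\infty(q(y)-1)y^{-1-\de}dy\le0.\]
Indeed, the integral is at most $y_0^{-\de}(C_1-1/\de)$ if $y_0\ge1$, and at most $C_1/(1-\de)+C_1-1/\de$ if $y_0<1$. So the mean of $q(\si\jz)$ with respect to the probability measure $\de\varrho^\de\si^{-1-\de}d\si$ on $[\varrho,\infty)$ does not exceed $1$, whatever $\ze$ is. The interval $[\varrho,\si_0]$ has mass $1-(\varrho/\si_0)^\de$. It thus contains a $\si$ with $(1-(\varrho/\si_0)^\de)\,\cE(U_\si)\le\cE(U)$. $\quad\square$

Two functions $g,g'$ of scales $\eps,\eps'$ will be called {\em $\eta$-close} if
\[\eps+\eps'\le\eta\quad\mbox{and}\quad|g(\eps\ze)-g'(\eps'\ze)|\le\eta\jz^A\quad(\ze\in\bR^d).\]

\begin{prop}\label{comp}
Let $g,g'$ be periodic, $\eta$-close, and dominated by normalized periodic weights $w,w'$ of scales $\eps,\eps'$. Let $t=\eps n\ge1$, $t'=\eps'n'\ge1$, and $|t-t'|\le\min(\eta,1)$. Suppose that either

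{\rm (a)} $g$ and $g'$ are regular, or

{\rm (b)} $w,w'$ are $\eta$-close, $\Ret T_n(g)\ge c\,T_n(wI)$, and $\Ret T_{n'}(g')\ge c\,T_{n'}(w'I)$.

\noindent Then
\[|\eps^dK_n(g)-\eps'^dK_{n'}(g')|\le C\eta^\de t^d.\]
\end{prop}

{\em Proof.} Both terms on the left are $O(t^d)$ by (\ref{sec}) and Proposition \ref{poly}, so we may assume that $\eta$ is small.

Suppose first that $g,g'$ are Hermitian and regular. Put $h=g(\eps\,\cdot)$, $h'=g'(\eps'\,\cdot)$, $\varrho=\eta^{1/(4A+1)}$, and $\Phi(\ze)=\hat\ph(\varrho\ze)$. Let $\om$ and $\om'$ run through the period lattices $2\pi\eps^{-1}\bZ^d$ and $2\pi\eps'^{-1}\bZ^d$. We claim that
\begin{equation}\label{alias}
\sum_\om|\Phi(\ze+\om)|^2\le1+C\varrho,\qquad\sum_{\om'}(|\Phi|^2h^{-1})(\ze+\om')\le(1+C\varrho)\,h'(\ze)^{-1}.
\end{equation}
In each sum, at most one point lies in the ball of radius $\varrho^{-2}$. In this ball $|\Phi|\le1$ and $h\ge(1-C\eta\varrho^{-4A})h'=(1-C\varrho)h'$. Outside it we have $|\Phi(\ze)|\le C\jz^{-L}$ and $h^{-1}\le C\jz^{2A}h'^{-1}$. This proves (\ref{alias}).

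Take $u$ on $\La_n$ with $(T_n(g)u,u)=\eps^d$, and let $U=\sum_xu(x)\ph_\varrho(\cdot-\eps x)$. Then $U$ is supported in $tP+B_\varrho$ and $\hat U(\ze)=\Phi(\ze)\hat u(\eps\ze)$. By (\ref{alias}), $\cE(U)\le1+C\varrho$. Translations change neither $\cE(U)$ nor $\hat U(0)$. So Lemma \ref{shrink}, with $C\varrho$ in place of $\varrho$, provides a $U'$ such that
\[{\rm supp}\,U'+B_\varrho\subset t'P,\qquad\hat U'(0)=\hat u(0),\qquad\cE(U')\le1+C\varrho^\de.\]
The sequence $u'(x)=\eps'^d(U'*\ph_\varrho)(\eps'x)$ is supported in $\La_{n'}$, and
\[\hat u'(\eps'\ze)=\sum_{\om'}(\Phi\hat U')(\ze+\om').\]
The Cauchy-Schwarz inequality and (\ref{alias}) give
\[\big(h'(\ze)\hat u'(\eps'\ze),\hat u'(\eps'\ze)\big)\le(1+C\varrho)\sum_{\om'}(h\hat U',\hat U')(\ze+\om'),\]
whence $(T_{n'}(g')u',u')\le(1+C\varrho^\de)\eps'^d$.

The function $U'$ is unchanged upon multiplication by a suitable smooth cutoff of diameter $O(t)$. Writing this as a convolution on the Fourier side and using the Cauchy-Schwarz inequality, we get $|\hat U'(\ze)|^2\le Ct^d\jz^A\cE(U')$. The terms with $\om'\ne0$ are therefore small, and $|\hat u'(0)-\hat u(0)|\le C\varrho\,t^{d/2}$. Now (\ref{var}) shows that
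\[\eps^dK_n(g)\le\eps'^dK_{n'}(g')+C\varrho^\de t^dI.\]
The roles of $g$ and $g'$ can be interchanged, which settles this case.

Suppose next that $g,g'$ are Hermitian and satisfy (b). Put $g_\tau=wI+\tau(g-wI)$ and define $g'_\tau$ likewise. For a small $c_1>0$, the inequalities in (b) hold for $g_\tau,g'_\tau$, with a smaller constant, in the strip $-c_1<\Ret\tau<1+c_1$. By (\ref{sec}), the function $\eps^dK_n(g_\tau)-\eps'^dK_{n'}(g'_\tau)$ is holomorphic and $O(t^d)$ there. On a fixed real segment around $\tau=0$ the symbols are regular, so that this function is $O(\eta^\de t^d)$. The two-constants theorem gives the assertion at $\tau=1$, with a smaller $\de$.

Finally, if $g,g'$ are not Hermitian, we repeat the last argument with $g_\tau=\Ret g+\tau\,\Imt g$ in a strip $|\Ret\tau|<c_1$. For real $\tau$ one of the two previous cases applies, and $g_i=g$. $\quad\square$

\begin{cor}\label{coef}
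If $g,g'$ are periodic, normalized, regular, and $\eta$-close, then $|\ka_j(g)-\ka_j(g')|\le C\eta^\de$ for all $j$.
\end{cor}

{\em Proof.} Let $\eta$ be small and $t_0=\eta^{-\de/(d+1)}$, with $\de$ from Proposition \ref{comp}. Use Propositions \ref{poly} and \ref{comp} with $n=i\lceil t_0/\eps\rceil$ and $n'=i\lceil t_0/\eps'\rceil$, $1\le i\le d+1$. At the points $t=\eps n$ the two polynomials differ by $O(t_0^{-1}+\eta^\de t_0^d)=O(t_0^{-1})$. Now interpolate. $\quad\square$

\section{Regularization of the Singularities}\label{S4}

From now on $a$ and $w$ are as in (\ref{sym}) and (\ref{Ainf}), and constants may depend on $a$. Consider the jets
\[J_j(\xi,\eps)=\big(\eps^{|\ga|}\partial^\ga f_j(\xi)\big)_{|\ga|\le M},\qquad|J_j|=F_j.\]
We have $F_j\ge c\eps^M$, and hence $\eps^{|\ga|}|\partial^\ga f_j|\le C_\ga F_j$ for all $\ga$. Taylor's formula gives
\begin{equation}\label{tay}
J_j(\xi+\eps\ze,\eps)={\mathcal T}_\ze J_j(\xi,\eps)+O\big(\eps\jz^{M+1}F_j(\xi,\eps)\big),
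\end{equation}
where ${\mathcal T}_\ze$ is a linear map of norm $O(\jz^M)$ that depends only on $\ze$. In particular, $F_j(\xi+\eps\ze,\eps)/F_j(\xi,\eps)$ and, by symmetry, its reciprocal are $O(\jz^{M+1})$. Thus
\[w_\eps=\prod_jF_j(\cdot,\eps)^{-2\al_j}\]
is a weight of scale $\eps$, with constants independent of $\eps$.

\begin{lem}\label{geo}
Let $0<\eps\le r\le1$, let $B$ be a cube of side $r$, and let $\xi\in B$.

{\rm (a)} The mean of $\log(F_j(\cdot,r)/|f_j|)$ over $B$ is at most $C$.

{\rm (b)} $|B\cap Z_\eps|\le C(\eps/r)^{1/M}|B|$.

{\rm (c)} $\int_Bw_\eps\le C|B|w_r(\xi)$ and $\int_{B\cap Z_\eps}w_\eps\le C(\eps/r)^\de|B|w_r(\xi)$.

{\rm (d)} There is a $C_2$ such that if $C_2r\le1$ and $B$ meets $Z_r$, then $B\subset Z_{C_2r}$.
\end{lem}

{\em Proof.} The function $f_j(\xi+r\,\cdot)/F_j(\xi,r)$ is bounded in $C^{M+1}$ on the cube $(B-\xi)/r$, and its $M$-jet is bounded away from zero there. This cube can hence be covered by boundedly many balls, on each of which some directional derivative of order at most $M$ of some component has modulus at least $c$. The one-dimensional sublevel set estimate along that direction yields
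\[\big|\{\xi'\in B:|f_j(\xi')|\le\la F_j(\xi',r)\}\big|\le C\la^{1/M}|B|\quad(\la>0).\]
This implies (a). It also implies (b), because
\begin{equation}\label{small}
F_j(\cdot,\eps)\ge2|f_j|\quad\mbox{entails}\quad|f_j|\le(\eps/r)F_j(\cdot,r).
\end{equation}

By (a), the mean of $\log w$ over $B$ is $\log w_r(\xi)+O(1)$. Using this at scale $\eps$, together with Jensen's inequality, we see that $w_\eps$ is at most $C$ times the moving average of $w$ over cubes of side $\eps$. So (\ref{Ainf}), applied to $B$ and its neighbors, gives $(|B|^{-1}\int_Bw_\eps^p)^{1/p}\le Cw_r(\xi)$. Now (c) follows from (b) and H\"older's inequality.

To prove (d), put $r'=C_2r$ and suppose $\xi\notin Z_{r'}$. On $B$ we then have $F_j(\cdot,r')\le C|f_j(\xi)|$ and $|f_j-f_j(\xi)|\le(C/C_2)|f_j(\xi)|$ for all $j$. If $C_2$ is large, this gives $|f_j|>(r/r')F_j(\cdot,r')$ on $B$. By (\ref{small}), $B$ does not meet $Z_r$. $\quad\square$

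Part (a) does not use (\ref{Ainf}). If all $\al_j\le0$, then $w\le w_r$, and so (a) shows that (\ref{Ainf}) is satisfied.

\begin{lem}\label{unc}
If $\eps\le1/n$, then $T_n(w_\eps)\ge c\,T_n(w_{1/n})$.
\end{lem}

{\em Proof.} Let $r=1/n$, and let $\mathcal P$ be the product of $d$ Poisson kernels of radius $e^{-r}$. A polynomial $q(e^{i\theta})$ of degree $k$ in one variable satisfies $\log|q|\le{\mathcal P}*\log|q|+kr$, as one checks for each linear factor. Applying this in each variable, we obtain $\log|\hat u|\le{\mathcal P}*\log|\hat u|+C$ for scalar $u$ on $\La_n$.

We have $|\log w_\eps-\log w_r|\le C\sum_j\log(F_j(\cdot,r)/|f_j|)$, and $\mathcal P$ varies by a bounded factor on cubes of side $r$. So Lemma \ref{geo}(a) shows that ${\mathcal P}*|\log w_\eps-\log w_r|\le C$. Since the integral of ${\mathcal P}(\xi)\log\langle\xi/r\rangle$ over $[-\pi,\pi]^d$ is bounded, also $|{\mathcal P}*\log w_r-\log w_r|\le C$. Altogether, by Jensen's inequality,
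\[w_r|\hat u|^2\le C\exp\big({\mathcal P}*\log(w_\eps|\hat u|^2)\big)\le C\,{\mathcal P}*(w_\eps|\hat u|^2).\]
Integrate over $\bT^d$. $\quad\square$

Fix a smooth $\psi:\bR\to[0,1]$ which is $0$ on $(-\infty,1/8]$ and $1$ on $[1/4,\infty)$, and define
\[a_\eps=\chi_\eps a+(1-\chi_\eps)w_\eps I,\qquad\chi_\eps=\prod_j\psi\big(|f_j|^2/F_j(\cdot,\eps)^2\big),\qquad\dot a_\eps=\eps\,\partial_\eps a_\eps.\]
Each of $a_\eps$, $\dot a_\eps$, $w_\eps$ has the form
\begin{equation}\label{form}
{\mathcal A}\big(\xi,J_1(\xi,\eps),\ldots,J_R(\xi,\eps)\big),
\end{equation}
where $\mathcal A$ does not depend on $\eps$, is smooth when all $J_j\ne0$, and is positively homogeneous of degree $-2\al_j$ in $J_j$. Hence $a_\eps$ is dominated by $w_\eps$. It is regular, because $|f_j|$ and $F_j$ are comparable where $\chi_\eps\ne0$. Moreover, $|\dot a_\eps|\le Cw_\eps$, while $a_\eps=a$ and $\dot a_\eps=0$ outside $Z_\eps$. By Lemma \ref{geo}(c), $a_\eps\to a$ in $L^1$. We put
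\[\fp(\xi,\eps)=\big(\cos\xi_1,\sin\xi_1,\ldots,\cos\xi_d,\sin\xi_d,\ J_1/F_1,\ldots,J_R/F_R\big)\in[-1,1]^D.\]

\begin{lem}\label{close}
Let $g_\eps$ be of the form {\rm (\ref{form})}, and put
\begin{equation}\label{eta}
\eta=|\fp(\xi,\eps)-\fp(\xi',\eps')|+\eps+\eps'.
\end{equation}
Then $g_\eps(\xi+\cdot)/w_\eps(\xi)$ and $g_{\eps'}(\xi'+\cdot)/w_{\eps'}(\xi')$ are $C\eta$-close, with an exponent $A$ that depends only on $M$ and the $\al_j$.
\end{lem}

{\em Proof.} By homogeneity, $g_\eps(\xi+\eps\ze)/w_\eps(\xi)$ is the value of $\mathcal A$ at the point $\xi+\eps\ze$ and the jets $J_j(\xi+\eps\ze,\eps)/F_j(\xi,\eps)$. The norms of these jets lie between $c\jz^{-M-1}$ and $C\jz^{M+1}$. On this range $\mathcal A$ has a Lipschitz constant bounded by a power of $\jz$. By (\ref{tay}), the primed and unprimed arguments differ by $O(\eta\jz^{M+1})$. $\quad\square$

\section{Arbitrary Analytic Singularities}\label{S5}

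Subanalytic will mean globally subanalytic. A function is {\em constructible} if it is a finite sum of products of subanalytic functions and of logarithms of positive subanalytic functions. We need three facts.

(I) If $\phi(\xi,y)$ is subanalytic and integrable in $\xi$ for each $y$, then $\int\phi(\xi,y)\,d\xi$ is constructible (\cite{CLR}, \cite[Theorem 1.3]{CM}).

(II) If $\phi(y,\eps)$ is constructible and tends to zero as $\eps\downarrow0$ for each $y$, then there are a $\de>0$ and a subanalytic function $\eps_0(y)>0$ such that $|\phi(y,\eps)|\le\eps^\de$ for $\eps<\eps_0(y)$ \cite[Proposition 1.5]{CM}.

(III) For small $\eps>0$, a constructible function of $\eps$ is a polynomial in $\log\eps$ whose coefficients are convergent Puiseux series. This is immediate from the Puiseux expansion of subanalytic functions of one variable.

The map $\fp$ and the condition $\xi\in Z_\eps$ are subanalytic on $[-\pi,\pi]^d\times(0,1]$. So (I) and (III) give
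\begin{equation}\label{vol}
|Z_\eps|\sim c\,\eps^{d-\mu}|\log\eps|^s\quad(\eps\to0)
\end{equation}
with a rational $\mu$ and an integer $s\ge0$. Here Lemma \ref{geo}(d), applied at a zero of some $f_j$, shows that $|Z_\eps|\ge c\eps^d$, so that $\mu\ge0$. Lemma \ref{geo}(b) shows that $\mu<d$.

\begin{lem}\label{omin}
Let $0<\be\le1$. Let $Y(\xi,\eps)$ be measurable in $\xi\in\bT^d$ and defined for $\eps$ in some subset of $(0,1]$. Suppose $|Y|\le1$ and $|Y(\xi,\eps)-Y(\xi',\eps')|\le\eta^\be$ with $\eta$ given by {\rm (\ref{eta})}. Then there is a polynomial $Q$ of degree at most $s$, with coefficients bounded by $C$, such that
\[\Big|\eps^{\mu-d}\int_{Z_\eps}Y(\xi,\eps)\db\xi-Q(\log\eps)\Big|\le C\eps^\de.\]
The constants $C$ and $\de$ depend on $\be$ but not on $Y$.
\end{lem}

{\em Proof.} For a bounded Borel function $\Phi$ on the cube ${\mathcal C}=[-2,2]^D$, put
\[\Psi_\Phi(\eps)=\eps^{\mu-d}\int_{Z_\eps}\Phi(\fp(\xi,\eps))\db\xi,\qquad(\Delta\Psi)(\eps)=\Psi(\eps)-\Psi(\eps/2).\]
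By (\ref{vol}),
\begin{equation}\label{tv}
|\Psi_\Phi(\eps)|\le C\|\Phi\|_\infty(1+|\log\eps|)^s.
\end{equation}
If $\Phi$ is semialgebraic, then (I), (III), and (\ref{tv}) show that $\Psi_\Phi(\eps)=Q_\Phi(\log\eps)+o(1)$ with $\deg Q_\Phi\le s$. In particular, $\Delta^{s+1}\Psi_\Phi\to0$.

Let $\Phi_y$ be the indicator of the orthant $\{x:x_i\le y_i\mbox{ for all }i\}$. The function $\phi(y,\eps)=\Delta^{s+1}\Psi_{\Phi_y}(\eps)$ is constructible, and (II) applies to it. The measure of $\{y\in{\mathcal C}:\eps_0(y)\le\eps\}$ is constructible and tends to zero, so it is $O(\eps^\de)$ by (III). With (\ref{tv}) we get $\int_{\mathcal C}|\phi(y,\eps)|dy\le C\eps^\de$.

A smooth $\Phi$ supported in $\mathcal C$ equals $(-1)^D\int(\partial_1\cdots\partial_D\Phi)(y)\,\Phi_y\,dy$, and thus $|\Delta^{s+1}\Psi_\Phi|\le C\eps^\de\|\Phi\|_{C^D}$. Let $\|\cdot\|$ be the H\"older norm of order $\be/2$ on $\mathcal C$. Given a H\"older function, we cut it off outside a neighborhood of $[-1,1]^D$, mollify it at the scale $c\eps^{\de/(2D)}$, and estimate the error by (\ref{tv}). With a smaller $\de$, this gives
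\[|\Delta^{s+1}\Psi_\Phi(\eps)|\le C\eps^\de\|\Phi\|.\]
If $\Phi$ is a polynomial, then $\Psi_\Phi-Q_\Phi(\log\cdot)$ tends to zero. We may therefore sum its differences $s+1$ times along geometric progressions, and we obtain
\begin{equation}\label{hol}
|\Psi_\Phi(\eps)-Q_\Phi(\log\eps)|\le C\eps^\de\|\Phi\|\quad(0<\eps\le1).
\end{equation}
By interpolation, the coefficients of $Q_\Phi$ are $O(\|\Phi\|)$. As $Q_\Phi$ is linear in $\Phi$, estimate (\ref{hol}) extends to the closure of the polynomials in $\|\cdot\|$. This closure contains all H\"older functions of order $\be$.

Finally, we may assume that $Y$ is real. The function
\[\Phi(x)=\inf_{\xi',\eps'}\big(Y(\xi',\eps')+|x-\fp(\xi',\eps')|^\be+\eps'^\be\big)\]
has bounded H\"older norm of order $\be$, and $|\Phi(\fp(\xi,\eps))-Y(\xi,\eps)|\le\eps^\be$. The assertion follows from (\ref{hol}) and (\ref{vol}). $\quad\square$

\begin{thm}\label{main}
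Let $a$ be given by {\rm (\ref{sym})}, assume {\rm (\ref{Ainf})}, and define $\mu$ and $s$ by {\rm (\ref{Z})} and {\rm (\ref{vol})}. Then there are numbers $c_j$, a polynomial $Q$, and a $\de>0$ such that
\[\log\det T_n(a)=\sum_{\mu<j\le d}c_jn^j+n^\mu Q(\log n)+O(n^{\mu-\de}).\]
We have $c_d=|P|\int\tr\log a\db\xi$. The degree of $Q$ is at most $s$ if $\mu\notin\bZ$ and at most $s+1$ if $\mu\in\bZ$.
\end{thm}

{\em Proof.} Since $a_\eps\to a$ in $L^1$, formula (\ref{der}) gives
\[\log\det T_n(a)=\log\det T_n(a_1)-\int_0^1\Theta_n(\eps)\frac{d\eps}\eps,\]
where
\[\Theta_n(\eps)=\int_{Z_\eps}\tr\big[\dot a_\eps(\xi)K_n(a_\eps(\xi+\cdot))\big]\db\xi.\]
Corollary \ref{smooth} takes care of $a_1$. Put $g_{\xi,\eps}=a_\eps(\xi+\cdot)/w_\eps(\xi)$ and
\[\theta_j(\eps)=\eps^{-d}\int_{Z_\eps}\tr\Big[\frac{\dot a_\eps(\xi)}{w_\eps(\xi)}\,\ka_j(g_{\xi,\eps})\Big]\db\xi.\]
Then
\begin{equation}\label{split}
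\int_0^1\Theta_n(\eps)\frac{d\eps}\eps=\sum_{j=0}^dn^j\int_{1/n}^1\eps^j\theta_j(\eps)\frac{d\eps}\eps+n^\mu\int_0^n\Xi_n(t)\frac{dt}t,
\end{equation}
where $n^\mu\,\Xi_n(t)$ is $\Theta_n(t/n)$ for $t<1$ and $\Theta_n(t/n)-\sum_j\theta_j(t/n)t^j$ for $t\ge1$.

By Lemma \ref{close} and Corollary \ref{coef}, a constant multiple of the integrand in $\theta_j$ satisfies the hypotheses of Lemma \ref{omin}. Hence
\[\theta_j(\eps)=\eps^{-\mu}\big(Q_j(\log\eps)+O(\eps^\de)\big),\qquad\deg Q_j\le s.\]
We may assume that $[\mu-\de,\mu)$ contains no integer. The $j$th term of the sum in (\ref{split}) is then a constant times $n^j$, plus $n^\mu\tilde Q_j(\log n)+O(n^{\mu-\de})$. The polynomial $\tilde Q_j$ has degree at most $s$ for $j\ne\mu$ and at most $s+1$ for $j=\mu$. The value of $\ka_d$ shows that $\eps^{d-1}\theta_d(\eps)$ is the derivative of $|P|\int\tr\log a_\eps\db\xi$, which gives the value of $c_d$. It remains to prove that the last integral in (\ref{split}) is a polynomial in $\log n$ of degree at most $s$ plus $O(n^{-\de})$.

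We first claim that, for $n\ge2$ and $0<t\le n$,
\begin{equation}\label{tail}
|\Xi_n(t)|\le C\min(t,1/t)^\de(\log n)^s.
\end{equation}
For $t\ge1$ this follows from Proposition \ref{poly} and (\ref{vol}). Let $t<1$, $r=1/n$, and $\eps=tr$. By Lemma \ref{unc},
\begin{equation}\label{pos}
\Ret T_n(a_\eps)\ge c\,T_n(w_rI).
\end{equation}
So (\ref{sec}) and Proposition \ref{poly} give $|K_n(a_\eps(\xi+\cdot))|\le Cn^d/w_r(\xi)$. We cover $Z_\eps$ by cubes of side $r$ and use Lemma \ref{geo}(c),(d) to get
\[|\Theta_n(\eps)|\le Cn^d\int_{Z_\eps}w_\eps/w_r\le Ct^\de n^d\,|Z_{\min(C_2r,1)}|\le Ct^\de n^\mu(\log n)^s.\]

We next claim that for each $t>0$ there is a polynomial $Q^t$ of degree at most $s$ such that
\begin{equation}\label{mid}
|\Xi_n(t)-Q^t(\log n)|\le C(t+1/t)^{A'}n^{-\de}\quad(n\ge t).
\end{equation}
Here and below $A'$ denotes constants independent of $t$. The terms containing the $\theta_j$ are already known to be of this form. It therefore suffices to check that
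\[Y(\xi,\eps)=\eps^d\,\tr\big[\dot a_\eps(\xi)K_n(a_\eps(\xi+\cdot))\big],\qquad\eps=t/n,\]
satisfies the hypotheses of Lemma \ref{omin} after division by $C(t+1/t)^{A'}$, with $\be$ independent of $t$. For $t\ge1$ this follows from Lemma \ref{close} and Proposition \ref{comp}(a).

For $t<1$ we work at the scale $r=1/n$. Take a Schwartz function $\psi_0$ with $\hat\psi_0=1$ on $P-P$, and put
\[g(\cdot)=\frac1{w_r(\xi)}\int_{\bR^d}a_\eps(\xi+\cdot-r\ze)\,\psi_0(\ze)\,d\ze.\]
The smoothing does not alter the Fourier coefficients that occur in $T_n$. Thus
\[Y(\xi,\eps)=t^d\,\tr\Big[\frac{\dot a_\eps(\xi)}{w_r(\xi)}\,r^dK_n(g)\Big].\]
By Lemma \ref{geo}(c), $g$ is dominated by the weight $w_r(\xi+\cdot)/w_r(\xi)$ of scale $r$. By (\ref{pos}), it satisfies the inequality in Proposition \ref{comp}(b). In both statements the constants are independent of $t$.

The weight $w_r=w_{\eps/t}$ is itself of the form (\ref{form}), since its jets arise from the $J_j(\xi,\eps)$ by multiplying the entries by $t^{-|\ga|}$. Lemma \ref{close} holds for it with a constant $O(t^{-A'})$, and $(w_r/w_\eps)^{\pm1}=O(t^{-A'})$. Consequently, the symbols $g$ that belong to $(\xi,t/n)$ and $(\xi',t/n')$ are $Ct^{-A'}\eta$-close at the scales $1/n$ and $1/n'$, and so are their weights. Proposition \ref{comp}(b) now gives the required estimate for $Y$, and (\ref{mid}) is proved.

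We use (\ref{tail}) and (\ref{mid}) for $n=n_0,n_0^2,\ldots,n_0^{s+1}$, where $n_0$ is the integral part of a large fixed power of $t+1/t$. By interpolation, the coefficients of $Q^t$ are $O(\min(t,1/t)^{\de})$ with a smaller $\de$. They are measurable in $t$ by (\ref{mid}). We apply (\ref{mid}) for $n^{-\de'}\le t\le n^{\de'}$ with a small $\de'$, and the two bounds for $\Xi_n$ and $Q^t$ for all other $t$. The result is
\[\int_0^n\Xi_n(t)\frac{dt}t=\int_0^\infty Q^t(\log n)\frac{dt}t+O(n^{-\de}),\]
and the integral on the right is a polynomial in $\log n$ of degree at most $s$. $\quad\square$

\section{Singularities Along a Manifold}\label{S6}

Let $N\subset\bR^d$ be a subspace of dimension $d-m\ge1$ with orthogonal projection $\Pi$. Let $h(\ze)=h(\Pi\ze)$ be positively homogeneous of degree $-2\al$, and suppose that $h$ is smooth and $\Ret h>0$ where $\Pi\ze\ne0$. We attach a number to $h$ as follows. The function
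\[H(\ze)=\psi(|\Pi\ze|^2)h(\ze)+(1-\psi(|\Pi\ze|^2))I\]
is regular of scale $1$ with the weight $\langle\Pi\ze\rangle^{-2\al}$. Write $\sin\xi=(\sin\xi_1,\ldots,\sin\xi_d)$. For $|\ze|\le1$, the symbols $\xi\mapsto H(\ze+\eps^{-1}\sin\xi)$ are periodic, normalized, and regular of scale $\eps$, and those of scales $\eps$ and $\eps'$ are $C(\eps+\eps')$-close. By Corollary \ref{coef}, their coefficients $\ka_m$ converge to a limit $\ka(\ze)$ as $\eps\to0$. The {\em local exponent} of $h$ is
\[\om(h)=(2\pi)^{-d}\int_N\tr\big[(2\al H(\ze)+\ze\cdot\nabla H(\ze))\,\ka(\ze)\big]d\ze.\]
By Euler's identity, only $|\ze|\le1/2$ contributes. The number $\om(h)$ also depends on $P$. Again by Corollary \ref{coef}, it changes continuously when $N$ and $h$ are rotated.

\begin{thm}\label{man}
Let $a$ be given by {\rm (\ref{sym})}. Suppose the zero sets $\Sigma_j$ of the $f_j$ are disjoint manifolds of dimension $m$, the kernel of $df_j(\si)$ is the tangent space of $\Sigma_j$ at each $\si\in\Sigma_j$, and $\al_j<(d-m)/2$. Put $\Sigma=\bigcup\Sigma_j$ and
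\[h_\si(\ze)=\lim_{\la\downarrow0}\la^{2\al_j}a(\si+\la\ze)\quad(\si\in\Sigma_j).\]
Then
\[\log\det T_n(a)=\sum_{j=m}^dc_jn^j+\Omega\,n^m\log n+O(n^{m-\de}),\qquad\Omega=\int_\Sigma\om(h_\si)\,d\si,\]
where $d\si$ is surface measure (counting measure if $m=0$).
\end{thm}

{\em Proof.} Let $\rho$ be the distance to $\Sigma$ and take $M=1$. Near $\Sigma_j$, the functions $|f_j|$ and $F_j$ are comparable to $\rho$ and $\rho+\eps$. Hence (\ref{Ainf}) holds, $\mu=m$, and $s=0$. In view of Theorem \ref{main}, only $\Omega$ has to be identified.

For this purpose we use another regularization. For $\eps\le\eps_0$, with $\eps_0$ small, let
\[a_\eps=\psi(\rho^2/\eps^2)\,a+(1-\psi(\rho^2/\eps^2))\,\eps^{-2\al_j}I\]
near $\Sigma_j$, and $a_\eps=a$ elsewhere. This symbol is again regular with the weight $w_\eps$. We have $|\dot a_\eps|\le Cw_\eps$, and $\dot a_\eps=0$ for $\rho>\eps$. Define $\Theta_n$, $\theta_j$, $\Xi_n$ as before, with $\{\rho\le\eps\}$ in place of $Z_\eps$. Then $\theta_j=O(\eps^{-m})$, and $\Xi_n(t)=O(1/t)$ for $t\ge1$. For $t<1$, (\ref{pos}) gives $\Xi_n(t)=O(\sum_jt^{d-m-2\al_j})$. Thus (\ref{split}) yields
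\[\log\det T_n(a)=\sum_{j>m}c'_jn^j-n^m\int_{1/n}^{\eps_0}\eps^m\theta_m(\eps)\frac{d\eps}\eps+O(n^m).\]
It suffices to show that $\eps^m\theta_m(\eps)\to-\int_\Sigma\om(h_\si)d\si$.

For $\si\in\Sigma_j$ and unit vectors $\nu$ in the normal space $N_\si$, the function $f_j(\si+r\nu)/r$ is smooth and nonzero up to $r=0$. So $r^{2\al_j}a(\si+r\nu)$ is smooth in $(\si,\nu,r)$ up to $r=0$. If $|\ze|\le\eps^{-1/2}$, then $\si+\eps\ze=\si'+\eps\ze'$ with $\si'\in\Sigma_j$, $\ze'\in N_{\si'}$, $|\si'-\si|\le C\eps|\ze|$, and $|\ze'-\Pi_\si\ze|\le C\eps|\ze|^2$. It follows that
\[\eps^{2\al_j}a_\eps(\si+\eps\ze)=H_\si(\ze)+O(\eps\jz^A).\]
For $|\ze|>\eps^{-1/2}$ this is trivial if $A$ is large enough.

Now let $\ze\in N_\si$ and $|\ze|\le1$. By Corollary \ref{coef}, $\ka_m(\eps^{2\al_j}a_\eps(\si+\eps\ze+\cdot))$ converges uniformly to the matrix $\ka(\ze)$ that belongs to $h_\si$. Direct differentiation shows that $\eps^{2\al_j}\dot a_\eps(\si+\eps\ze)$ converges uniformly to $-2\al_jH_\si(\ze)-\ze\cdot\nabla H_\si(\ze)$. In the coordinates $\xi=\si+\eps\ze$ we have $d\xi=\eps^{d-m}(1+O(\eps))\,d\ze\,d\si$, and the asserted limit follows. $\quad\square$

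\section{Three Particular Singularities}\label{S7}

All symbols in this section are scalar. In the first two propositions, both sides of the formula are continuous under rotations. In the proofs we may therefore assume that $N$ is spanned by the lattice $\Ga=N\cap\bZ^d$. Let $|\Ga|$ be its covolume. The set
\[\Sigma_\Ga=\{\xi\in\bT^d:z\cdot\xi\in2\pi\bZ\mbox{ for all }z\in\Ga\}\]
is a torus of volume $(2\pi)^m|\Ga|$ with normal space $N$. By Theorem \ref{man}, $\om(h)$ can be read off from any one symbol with $\Sigma=\Sigma_\Ga$ and $h_\si=h$. The measure $|F|$ of a vertex $F$ is understood to be $1$.

\begin{prop}\label{one}
Let $N=\bR\nu$ with $|\nu|=1$, let $\al<1/2$, and put $\be=(\log h(-\nu)-\log h(\nu))/(2\pi i)$. Then
\[\om(h)=\frac{\al^2-\be^2}{2(2\pi)^{d-1}}\sum_F|F|\,|\nu\cdot\nu_F|,\]
where $F$ runs through the facets of $P$ and $\nu_F$ is the unit normal of $F$.
\end{prop}

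{\em Proof.} Let $z=|z|\nu$ generate $\Ga$. We take $a(\xi)=a_0(z\cdot\xi)$, where $a_0(\theta)=c_0|e^{i\theta}-1|^{-2\al}e^{i\be(\theta-\pi)}$ for $0<\theta<2\pi$ and $c_0$ is chosen so that $h_\si=h$. This is of the form (\ref{sym}) with $f_1=e^{iz\cdot\xi}-1$. The $\ell\times\ell$ Toeplitz determinant of $a_0$ is asymptotic to a nonzero multiple of $c_0^\ell\,\ell^{\al^2-\be^2}$ \cite[Chapter 10]{BS}. By Theorem \ref{man} for $d=1$, our branch of its logarithm is therefore $c_1\ell+(\al^2-\be^2)\log\ell+O(1)$.

The matrix $T_n(a)$ is the direct sum of such Toeplitz matrices, one for each line parallel to $z$ that meets $\La_n$. The number of these lines is asymptotic to $\frac12|z|n^{d-1}\sum|F||\nu\cdot\nu_F|$. The average of $\log\ell$ over them is $(1+o(1))\log n$, and $\sum\ell=\#\La_n$ is a polynomial in $n$. It remains to divide by $|\Sigma_\Ga|=(2\pi)^{d-1}|z|$. $\quad\square$

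For $\al=0$ this is the coefficient in Widom's conjecture \cite{Sob}. The next case is that of $a=|p|^2$, where $p$ is a complex trigonometric polynomial for which $0$ is a regular value. Such zeros have codimension two and persist under small perturbations of $p$. Here $h_\si(\ze)=|\ze\cdot\nabla p(\si)|^2$.

\begin{prop}\label{two}
Let $\dim N=2$ and let $h$ be a positive definite quadratic form on $N$. For a $(d-2)$-dimensional face $F$ of $P$, let $\nu_F,\nu_F'$ be the outer unit normals of the two facets containing $F$. Denote by $\phi_F$ the angle between them, and by $\pi-\vt_F\in[0,\pi]$ the angle between their projections to $N$ in the metric $h$. Then
\[\om(h)=-\frac1{(2\pi)^{d-2}}\sum_F\frac{|F|}{\sin\phi_F}\left(\frac{h(\nu_F)h(\nu'_F)}{\det h}\right)^{1/2}\frac{\sin\vt_F}{\vt_F}\,\frac{\pi^2-\vt_F^2}{12\pi}.\]
For $d=2$ this reads $\om(h)=-\sum_F(\pi^2-\vt_F^2)/(12\pi\vt_F)$.
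\end{prop}

{\em Proof.} We use Kac's random walk interpretation \cite{Kac}. Choose a symmetric probability distribution $p$ on $\Ga$ with $p(0)\ge1/2$, whose support is finite and generates $\Ga$, and whose covariance form $\sum p(z)(z\cdot\ze)^2$ is a multiple of $h$. This is possible because every positive definite form is a positive combination of squares $(z\cdot\ze)^2$. A constant factor in the symbol does not affect $\Omega$. We may thus assume that the covariance form is $h$ and work with $a=1-\hat p=\frac12\sum p(z)|e^{iz\cdot\xi}-1|^2$. We have
\[-\log\det T_n(a)=\sum_{\ell\ge1}\frac1\ell\,\tr T_n(\hat p)^\ell=\sum_{\ell\ge1}\frac{p_\ell}\ell\,\bE\cL_n(S_\ell).\]
Here $p_\ell$ is the probability that the walk is at the origin after $\ell$ steps, and $S_\ell$ is the range of the walk conditioned on this event. By the local limit theorem, $p_\ell\sim|\Ga|/(2\pi\ell\sqrt{\det h})$. The invariance principle for bridges says that $\ell^{-1/2}S_\ell$ converges in law to the range $W$ of a Brownian bridge with covariance form $h$. Each half of the conditioned walk has a bounded density with respect to the free walk, and so $D_\ell=1+{\rm diam}\,S_\ell$ satisfies $\bE D_\ell^k=O(\ell^{k/2})$ for all $k$.

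By Lemma \ref{count}, $|P(t,y)|=\sum v_j(y)t^j$ for $t>C_0|y|$, where $v_j$ is positively homogeneous of degree $d-j$. Likewise, $\cL_n(S_\ell)=\sum q_jn^j$ for $n\ge CD_\ell$. In this range the number of lattice points and the volume differ by $O(n^{d-1})$. Interpolation gives $q_j=O(D_\ell^{d-j})$ and $q_{d-2}=v_{d-2}(y(S_\ell))+O(D_\ell)$. It follows that
\[\Big|\cL_n(S_\ell)-\sum q_jn^j\Big|\le CD_\ell^{d+1}/n\quad\mbox{for all }n.\]
We use this for $\ell\le n^2$, and $\cL_n\le Cn^d$ for $\ell>n^2$. Summation yields
\[-\log\det T_n(a)=c'n^d+c''n^{d-1}+n^{d-2}\sum_{\ell\le n^2}\frac{p_\ell}\ell\,\bE q_{d-2}+O(n^{d-2}),\]
and hence
\begin{equation}\label{br}
\om(h)=-\frac{\bE v_{d-2}(y(W))}{(2\pi)^{d-2}\,\pi\sqrt{\det h}}.
\end{equation}

Let $y_F,y'_F$ be the coordinates of $y$ that belong to $\nu_F,\nu'_F$. The derivative of $|P(1,\tau y)|$ in $\tau$ is minus the sum of the areas of the facets, weighted by the $y_i$. Within the facet with normal $\nu_F$, the face $F$ moves inward at the speed $(y_F'-y_F\cos\phi_F)/\sin\phi_F$. A second differentiation thus gives
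\begin{equation}\label{quad}
v_{d-2}(y)=\sum_F|F|\,\frac{2y_Fy'_F-(y_F^2+y_F'^2)\cos\phi_F}{2\sin\phi_F}.
\end{equation}

For a standard planar bridge, let $y(e)$ be the maximum of its component along the unit vector $e$. It is classical that $\bE y(e)^2=1/2$. For unit vectors at the angle $\pi-\vt$, define the continuous function $\ga$ on $(0,\pi)$ by
\[\bE y(e)y(e')=\tfrac12\,e\cdot e'+\ga(\vt)\sin\vt.\]
We insert this into (\ref{quad}), working in the metric $h$. The terms coming from $\frac12\,e\cdot e'$ and from the squares add up to $\frac12\bE v_{d-2}((\nu_i\cdot X)_i)$, where $X$ is a Gaussian vector with covariance form $h$. This is zero, because $y_i=\nu_i\cdot X$ merely translates the polytope. Consequently,
\begin{equation}\label{ev}
\bE v_{d-2}(y(W))=\sum_F\frac{|F|}{\sin\phi_F}\sqrt{h(\nu_F)h(\nu_F')}\;\ga(\vt_F)\sin\vt_F,
\end{equation}
with $\ga(\vt)\sin\vt$ extended continuously to $[0,\pi]$.

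To find $\ga$, take $d=2$, the Euclidean metric, and any convex polygon $P$. The Dirichlet heat trace of $P$ equals $(2\pi\tau)^{-1}\bE|P(1,\sqrt\tau\,y(W))|$. By (\ref{ev}), its constant term as $\tau\to0$ is $(2\pi)^{-1}\sum\ga(\vt_F)$, the $\vt_F$ being the interior angles. This term is known to be $\sum(\pi^2-\vt_F^2)/(24\pi\vt_F)$ \cite{BeSr}. So the continuous function $\ga(\vt)-(\pi^2-\vt^2)/(12\vt)$ sums to zero over the angles of each triangle. By Cauchy's functional equation, it is a multiple of $\vt-\pi/3$, and the square shows that this multiple is zero. Now combine (\ref{br}) and (\ref{ev}). $\quad\square$

For $d=2$ and the Laplacian, we recover the corner term of \cite{CP}, \cite{IK}. As another example, $a=|1+e^{i\xi_1}+e^{i\xi_2}|^2$ has two zeros, at each of which the square $P=[0,1]^2$ has the angles $\vt_F=\pi/3,\pi/3,2\pi/3,2\pi/3$. Thus $\det T_n(a)\sim E\,n^{-7/6}\exp(c_2n^2+c_1n)$.

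Our last example is a degenerate zero. In it, $\Ga$ and $\ze$ denote the gamma and zeta functions.

\begin{prop}\label{frac}
Let $P=[0,1]^2$, let $q\ge2$ be an integer, put $\phi(\theta)=2-2\cos\theta$, and let $a(\xi)=\phi(\xi_1)+\phi(\xi_2)^q$. Then
\[\log\det T_n(a)=c_2n^2+c_1n-\frac{\Ga(1+1/q)\,\ze(1+1/q)}{2^{1/q}\,\pi}\,n^{1-1/q}+O(n^{1-1/q-\de}).\]
\end{prop}

{\em Proof.} We have $a=|f|^2$ with $f=(e^{i\xi_1}-1,(e^{i\xi_2}-1)^q)$. The set $Z_\eps$ lies between two sets of the form $|\xi_1|+|\xi_2|^q\le{\rm const}\cdot\eps$. Hence $\mu=1-1/q$ and $s=0$, and by Theorem \ref{main} we need only find the constant $Q$.

Let $\ell=n+1$ and let $T$ be the $\ell\times\ell$ Toeplitz matrix of $\phi^q$. Define $x(\la)\ge0$ by $2\cosh x=2+\la$. The $\ell\times\ell$ Toeplitz determinant of $\phi+\la$ is $\sinh((\ell+1)x)/\sinh x$. Therefore
\[\log\det T_n(a)=(\ell+1)\,\tr x(T)+\tr y_\ell(T),\qquad y_\ell=\log\frac{1-e^{-2(\ell+1)x}}{2\sinh x}.\]
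The function $y_\ell$ is monotone with variation $O(\log\ell)$ on $[0,4^q]$, and $T$ differs from a circulant by a matrix of rank at most $2q$. It follows that
\begin{eqnarray*}
\tr y_\ell(T)&=&\frac\ell\pi\int_0^\pi y_\ell(\phi(\theta)^q)\,d\theta+O(\log\ell)\\
&=&c'\ell+\frac{\ell^{1-1/q}}\pi\Big(\int_0^\infty\log(1-e^{-2\theta^q})\,d\theta+o(1)\Big).
\end{eqnarray*}
The last integral is $-2^{-1/q}\Ga(1+1/q)\ze(1+1/q)$.

It remains to consider $\tr x(T)=\frac1\pi\int_0^\pi\log\det(T+\phi(\theta))\,d\theta$. For $\la>0$, let $\ga_k(\la)$ be the Fourier coefficients of $\log(\phi^q+\la)$. By Szeg\H{o}'s strong limit theorem, $\log\det(T+\la)-\ell\ga_0$ is nonnegative and increases to $E(\la)=\sum_{k\ge1}k|\ga_k|^2$. As $\la\to0$, the coefficient $\ga_k$ is both $O(|\log\la|/k)$ and $O(\la^{-2}k^{-2})$, so that $E(\la)=O(|\log\la|^3)$. For $\ell^{-q}\le\la\le4$, the symbol $\phi^q+\la$ is regular of scale $\ell^{-1/2}$, and Corollary \ref{smooth} shows that $\log\det(T+\la)=\ell\ga_0+E(\la)+O(\ell^{-1})$. The set on which $\phi(\theta)<\ell^{-q}$ has measure $O(\ell^{-1})$. Hence $(\ell+1)\,\tr x(T)$ is a quadratic polynomial in $\ell$ plus $O(\log^3\ell)$, and it does not contribute to $Q$. $\quad\square$

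\end{document}
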